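\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip\par\noindent}

\title{Induced subdivisions and chromatic number:\\ Scott's conjecture holds up to a power of $\log\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scott conjectured in 1997 that graphs with bounded clique number and no induced subdivision of a fixed graph $H$ have bounded chromatic number. This is false: Burling graphs are counterexamples, with $n$ vertices and chromatic number of order $\log\log n$. How much worse can a counterexample be? The best upper bound in the literature, due to Nguyen, Scott and Seymour, is a power of $\log n$.

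We prove that for every graph $H$ and every $\nu$ there exists $c$ such that every graph with $n\ge 16$ vertices, clique number at most $\nu$, and no induced subdivision of $H$ has chromatic number at most $(\log\log n)^c$. This is best possible apart from the value of $c$.
\end{abstract}

\section{Introduction}

We consider finite simple graphs, and write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$. Logarithms are to base two. A graph is {\em $H$-subdivision-free} if none of its induced subgraphs is a subdivision of $H$.

Scott~\cite{scott} conjectured that for every $H$, the $H$-subdivision-free graphs of bounded clique number have bounded chromatic number. This holds when $H$ is a forest~\cite{scott} or a cycle~\cite{longholes}, and for a common generalization of the two~\cite{bananas}. But Pawlik, Kozik, Krawczyk, Laso\'n, Micek, Trotter and Walczak~\cite{pawlik} disproved it, by showing that the triangle-free graphs of Burling~\cite{burling} are {\em string graphs}, that is, intersection graphs of curves in the plane. (String graphs are $H$-subdivision-free when $H$ is the $1$-subdivision of $K_5$.) Krawczyk and Walczak~\cite{KW} extended the construction:

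\begin{thm}\label{lower}
For every $\nu\ge 2$ and infinitely many $n$, there is an $n$-vertex string graph with clique number $\nu$ and chromatic number $\Omega((\log\log n)^{\nu-1})$.
\end{thm}

Chudnovsky, Scott and Seymour~\cite{CSS} raised the possibility that Burling graphs are the only reason for the failure of Scott's conjecture. They studied classes in which large chromatic number forces a ball of bounded radius with large chromatic number, and for these classes the suggestion was confirmed by Abrishami, Bria\'nski, Davies, Du, Masa\v{r}\'ikov\'a, Rz\k{a}\.zewski and Walczak~\cite{ABD}; see also~\cite{HIMW}. Those results are qualitative, and do not tell us how badly the conjecture can fail. For that, the best general bound is due to Nguyen, Scott and Seymour~\cite{NSS}:

\begin{thm}\label{polylog}
For every graph $H$ and every $\nu\ge 1$, every $n$-vertex $H$-subdivision-free graph with clique number at most $\nu$ has chromatic number at most $(\log n)^{O(1)}$.
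\end{thm}

There is an exponential gap between \ref{lower} and \ref{polylog}. We will show that the lower bound has the right form.

\begin{thm}\label{main}
For every graph $H$ and every $\nu\ge 1$ there exists $c$ such that if $G$ is $H$-subdivision-free, with $n\ge 16$ vertices and $\omega(G)\le\nu$, then $\chi(G)\le(\log\log n)^c$.
\end{thm}

In particular, $G$ has a stable set of size at least $n/(\log\log n)^c$. By \ref{lower}, the exponent must in general grow with $\nu$; we make no attempt to optimize it.

The theorem applies to every class with an excluded induced minor, and so to string graphs. For these, Fox and Pach~\cite{FP} gave a polylogarithmic bound. Double-logarithmic bounds have been published for some special geometric classes, such as rectangle overlap graphs~\cite{KPW,KW} and triangle-free intersection graphs of L-shapes~\cite{walczak}, and the question for line segments is raised in~\cite{pawlik,KW,walczak}. Our proof uses no geometry.

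Several of our tools are adapted from~\cite{longholes,CSS}: multicovers, the reduction of the radius of a ball, covers whose apex is a clique of maximum size, and the ``earthed'' vertices behind the last step of the proof. VC-dimension was first applied to Scott's conjecture by Bousquet and Thomass\'e~\cite{BT}. The main new idea is to work with improper colourings in which each monochromatic component is dominated by at most $D$ vertices. We show that, after deleting a set of small chromatic number, $D$ can be replaced by $\sqrt D$ with no increase in the number of colours. Starting from $D=n$, this is needed only $\log\log n$ times.

Sections 2--4 contain the tools, section 5 describes how they will be used, and sections 6--8 contain the main argument.

\section{Fans and spiders}

Fix $t\ge 4$ and $\nu\ge 1$. A subdivision is {\em proper} if every edge is subdivided at least once. Let us call $G$ {\em restricted} if $\omega(G)\le\nu$ and no induced subgraph of $G$ is a proper subdivision of $K_t$. Such a subdivision contains an induced subdivision of every graph with at most $t$ vertices, so it suffices to prove \ref{main} for restricted graphs. From now on $G$ is a restricted graph with at most $n\ge16$ vertices. Constants, including those hidden in $O(\cdot)$ and $\Omega(\cdot)$, may depend on $t$ and $\nu$.

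We write $N(v)$ for the set of neighbours of $v$, and $\chi(A)$ for $\chi(G[A])$. A set $A$ is {\em connected} if $G[A]$ is, and its {\em components} are the vertex sets of the components of $G[A]$. Two sets are {\em anticomplete} if they are disjoint and no edge joins them, and a vertex is {\em complete} to a set if it is adjacent to all its members. A set $Y$ {\em dominates} $A$ if every vertex of $A$ has a neighbour in $Y$. By Ramsey's theorem, any $a^\nu$ vertices of $G$ include a stable set of size $a$.

\begin{thm}\label{vc}
There is a constant $d$ such that:
\begin{itemize}
\item for each $Y\subseteq V(G)$, there are at most $(|Y|+1)^d$ different sets $N(v)\cap Y$;
\item if $\pi$ is a probability distribution on $V(G)$ and $0<\varepsilon\le1$, then some $O(\varepsilon^{-2})$ vertices in the support of $\pi$ dominate $\{v:\pi(N(v))\ge\varepsilon\}$.
\end{itemize}
\end{thm}
\Proof Theorem 3.3 of~\cite{CSS} says that in a graph with bounded clique number and no induced $1$-subdivision of a fixed complete bipartite graph, every big enough set $Y$ contains two vertices whose common neighbours all have a third neighbour in $Y$. This applies to $G$. Hence the sets $N(v)$ have bounded VC-dimension, and the two statements are the Sauer--Shelah lemma and the $\varepsilon$-net theorem (see~\cite{HW}).~\bbox

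\begin{thm}\label{star}
For every $r\ge0$ there exists $c$ with the following property. Let $a\ge3$, let $G[K]$ have radius at most $r$, and let $K$ dominate a set $Y\subseteq V(G)\setminus K$ with $|Y|\ge a^c$. Then there is an induced subdivision of $K_{1,a}$, with legs of length at most $r+1$, whose leaves are in $Y$ and whose other vertices are in $K$.
\end{thm}
\Proof We use induction on $r$, and may assume that $Y$ is stable. The case $r=0$ is clear. Let $r>0$, and let $K'$ be the set of vertices within distance $r-1$ of a central vertex in $G[K]$. If $K'$ dominates half of $Y$ we apply the inductive hypothesis, so we may assume that $Y$ is anticomplete to $K'$. Choose $L\subseteq K\setminus K'$ minimal dominating $Y$. We are done if a vertex of $L$ has $a$ neighbours in $Y$, so $|L|\ge|Y|/a$. Apply the inductive hypothesis to $K',L$. By minimality, each leaf of the resulting tree has a neighbour in $Y$ with no other neighbour in $L$, and we add these neighbours to the tree. This proves \ref{star}.~\bbox

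Let $X_1,\ldots,X_m$ be pairwise anticomplete connected sets, with union $X$. An {\em $r$-fan} to $X_1,\ldots,X_m$ is a sequence of paths $P_1,\ldots,P_m$ of $G\setminus X$, each with $r$ vertices and all with the same first vertex, such that for all $i,j$:
\begin{itemize}
\item the last vertex of $P_j$ has a neighbour in $X_i$ if and only if $i=j$; and
\item the other vertices of $P_j$, called {\em inner} vertices, have no neighbours in $X$.
\end{itemize}
The paths need not be induced, and may share inner vertices.

\begin{thm}\label{fan}
There is a constant $m$ with the following property. Let $2\le r\le6$, and let $\mathcal F$ be a set of $r$-fans to $X_1,\ldots,X_m$. Then there is a set of $O(1)$ vertices, each in some member of $\mathcal F$, that dominates at least one inner vertex of every member of $\mathcal F$.
\end{thm}
\Proof Write $F\to F'$ if some vertex of $F$ is adjacent to an inner vertex of $F'$. Thus $F\to F$.

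\claim{1}{If $m$ and $N$ are big enough constants, then among any $N$ members of $\mathcal F$ there are two, $F$ and $F'$, with $F\to F'$.}
Suppose not. Then the $N$ fans are pairwise disjoint, and every edge between two of them joins last vertices. Order the fans, and let $p_j(F)$ be the last vertex of the $j$th path of $F$. By the product Ramsey theorem~\cite{GRS}, we can keep many of the fans and many of the indices so that, for $F<F'$ and $i\ne j$, whether $p_i(F),p_j(F')$ are adjacent depends only on whether $i<j$. They are never adjacent, since otherwise a diagonal of this array of vertices would be a clique of size more than $\nu$.

Keep just enough indices that \ref{star} gives, within the remaining paths of each fan, an induced subdivided star whose leaves are $\binom t2$ last vertices and whose other vertices are inner. As there are many fans, some $t$ of these stars use the same set of indices. Assign these indices bijectively to the pairs of the $t$ fans. If $j$ is assigned to $\{F,F'\}$, join $p_j(F),p_j(F')$ by a shortest path with interior in $X_j$. Deleting the unused legs leaves an induced proper subdivision of $K_t$, a contradiction. This proves (1).

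\bigskip
The rest is a fractional domination argument, as in~\cite{HLNT}. By (1), if $F,F'$ are sampled independently from any distribution on $\mathcal F$, then $F\to F'$ with probability at least $N^{-2}$. By the minimax theorem, there is a random $F\in\mathcal F$ such that $F\to F'$ with probability at least $N^{-2}$ for each fixed $F'$. Let $\pi$ be the distribution of a uniformly random vertex of $F$. Every $F'$ has an inner vertex $v$ with $\pi(N(v))\ge(Nmr)^{-2}$, and the result follows from \ref{vc}. This proves \ref{fan}.~\bbox

We fix this value of $m$. For $a\ge3$, an {\em $a$-spider} is an induced subdivision of $K_{1,a}$ in which each leg has length two or three. Its leaves are its {\em feet}, and its other vertices form its {\em body}. By a theorem of Mader~\cite{mader}, we may fix an integer $\alpha\ge3$ such that every graph with average degree at least $\alpha$ has a subdivision of $K_t$ as a subgraph.

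\begin{thm}\label{count}
Let $Y$ be stable, and let $\mathcal S$ be a nonempty set of $\alpha$-spiders with feet in $Y$. Suppose that their bodies are pairwise anticomplete, are disjoint from $Y$, and have no neighbours in $Y$ except their own feet. Then $|\mathcal S|<|Y|$. In particular, among any $\alpha$ $\alpha$-spiders with the same feet, some two have bodies that are not anticomplete.
\end{thm}
\Proof The spiders and $Y$ together induce a proper subdivision of a bipartite graph with $|\mathcal S|+|Y|$ vertices and $\alpha|\mathcal S|$ edges. If $|\mathcal S|\ge|Y|$, this bipartite graph contains a subdivision of $K_t$, and so $G$ contains an induced proper subdivision of $K_t$, which is impossible.~\bbox

\begin{thm}\label{paths}
There is an integer constant $\beta$ with the following property. Let $\mathcal L$ be a set of paths of length at most two with the same first vertex, let $K$ be the union of their vertex sets, and let $Y\subseteq V(G)\setminus K$. Suppose that no $a$-spider has its body in $K$ and its feet in $Y$. Then:
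\begin{itemize}
\item there do not exist $L_i\in\mathcal L$ and $y_i\in Y$ $(1\le i\le a^\beta)$ such that $y_i$ has a neighbour in $L_j$ if and only if $i=j$;
\item the union of at most $a^\beta$ of the paths dominates all vertices of $Y$ with a neighbour in $K$;
\item there exists $Z\subseteq Y$ with $|Z|\le a^\beta$ such that every path in $\mathcal L$ with a neighbour in $Y$ has a neighbour in $Z$.
\end{itemize}
\end{thm}
\Proof If such $L_i,y_i$ exist, each vertex of $\bigcup L_i$ is adjacent to at most one $y_i$. For suitable $\beta$, \ref{star} gives a subdivided star with $a+1$ leaves among the $y_i$. At most one of its legs has length one, so it contains an $a$-spider, a contradiction. The other two statements follow from the first, by choosing a minimal set of paths, or a minimal set $Z$, with the required property.~\bbox

\section{Finding a large ball}

Let $\sigma,D\ge1$. A set is {\em $(\sigma,D)$-basic} if each of its components either has chromatic number at most $\sigma$, or is dominated by at most $D$ vertices of $G$. Let $\mu_{\sigma,D}(A)$ be the minimum number of $(\sigma,D)$-basic sets with union $A$; we usually omit the subscripts. The function $\mu$ is monotone and subadditive, and $\mu(A)$ is the maximum of $\mu$ over the components of $A$. If $|Z|=O(D)$, then the set consisting of $Z$ and all its neighbours has $\mu=O(1)$.

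Let $\lambda\ge\log\log n$ be a parameter. A set $A$ is {\em $k$-large} if $\mu(A)>\lambda^k$. We will make statements such as ``every sufficiently large set has a large subset with property $P$''. This means that for each $k\ge0$ there exists $k'$ such that every $k'$-large set has a $k$-large subset with property $P$, where $k'$ {\em does not depend on $G,n,\lambda,\sigma$ or $D$}. When a lemma has a hypothesis of this kind, the constants in its conclusion may depend on the function $k\mapsto k'$ in the hypothesis.

Any bounded number of such steps can be performed in succession. Two steps that we use often are deleting a set that is not $k''$-large, for some fixed $k''$, and partitioning a set into $O(\lambda)$ parts and keeping the part with $\mu$ maximum.

\begin{thm}\label{order}
Let $C\subseteq V(G)$ and $f:C\to\{1,\ldots,n\}$. For each $i$, let $\partial_i$ be the set of vertices of $C$ equal or adjacent to an end of an edge $uv$ of $G[C]$ with $f(u)\le i<f(v)$. If $\mu(f^{-1}(i))\le b$ and $\mu(\partial_i)\le b$ for all $i$, then $\mu(C)\le(2\lceil\log\log n\rceil+4)b$.
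\end{thm}
\Proof We prove the following by induction on $h$: if $C'\subseteq C$, and $\{1,\ldots,n\}$ can be partitioned into at most $2^{2^h}$ intervals $I$ with $\mu(C'\cap f^{-1}(I))\le2b$, then $\mu(C')\le(2h+4)b$. This is clear for $h=0$.

For $h>0$, divide the intervals into at most $2^{2^{h-1}}$ groups, each of at most $2^{2^{h-1}}$ consecutive intervals. This divides $C'$ into groups as well. Let $Q$ be the set of vertices of $C'$ with a neighbour in another group, and let $S$ be the set of vertices of $C'\setminus Q$ with a neighbour in $Q$. Within each group, $Q\cup S$ is included in the union of two sets $\partial_i$. No edge of $G[S]$ joins different groups, so $\mu(S)\le2b$. Each component of $C'\setminus S$ is included in $Q$ or in one group, and the inductive hypothesis applies to each group, and also to $Q$ (with one interval for each group). This proves \ref{order}.~\bbox

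An {\em $(r,\Delta)$-ball in $A$} is a set $W\subseteq A$ for which there are a {\em centre} $x\in A$ and a {\em support} $Y\subseteq A$ with $|Y|\le\Delta$, such that every vertex of $W$ is joined to $x$ by a path of length at most $r$ with interior in $Y$.

\begin{thm}\label{radius}
Let $3\le r\le5$ and $A_0\subseteq V(G)$. If every sufficiently large subset of $A_0$ contains a large $(r,\Delta)$-ball, then every sufficiently large subset of $A_0$ contains a large $(r-1,m\Delta)$-ball.
\end{thm}
\Proof Fix $k$, and suppose that $W_0\subseteq A_0$ is sufficiently large and contains no $k$-large $(r-1,m\Delta)$-ball. For $j=1,\ldots,m$, choose a large $(r,\Delta)$-ball in $W_{j-1}$, with centre $x_j$ and support $Y_j$. Delete from it all vertices joined to one of $x_1,\ldots,x_j$ by a path of length less than $r$ with interior in $Y_1\cup\cdots\cup Y_j$. What remains is a large set $W_j$.

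For $i<j$, the vertices $x_i,x_j$ are distinct and nonadjacent, and have no common neighbour in $Y_i\cup Y_j$. So for each $w\in W_m$, its paths to $x_1,\ldots,x_m$ have length exactly $r$, and with their last vertices removed they form an $r$-fan to $\{x_1\},\ldots,\{x_m\}$. By \ref{fan}, $W_m$ is the union of $O(1)$ $(r-1,m\Delta)$-balls in $W_0$, a contradiction. This proves \ref{radius}.~\bbox

A {\em cover} is a pair $(W,\rho)$, where $W\subseteq V(G)$ and $\rho$ assigns to each $w\in W$ a neighbour $\rho(w)$. The vertices in $\rho(W)$ are its {\em rays}, and an {\em apex} is a vertex adjacent to all the rays. A {\em restriction} is obtained by replacing $W$ by a subset. The cover is {\em large} if $W$ is, and it is {\em in $A$} if $W\cup\rho(W)\subseteq A$. It is a {\em $\xi$-cover in $A$} if in addition there is a clique of $\xi$ apexes in $A$.

\begin{thm}\label{control}
Every sufficiently large set contains a large $1$-cover $(W,\rho)$ with an apex anticomplete to $W$.
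\end{thm}
\Proof It suffices to show that every sufficiently large set contains a large $(5,n)$-ball. For then \ref{radius} gives a large ball with $r=2$, and we delete its centre and the neighbours of its centre. So fix $k$, and suppose that $A$ is sufficiently large and contains no $k$-large $(5,n)$-ball. We measure distance in $G[A]$.

\claim{1}{Every sufficiently large $C\subseteq A$ includes a connected set $X$, and a large set whose vertices all have the same distance $r\in\{3,4,5,6\}$ from $X$.}
We may assume that $C$ is connected. Number its vertices $v_1,v_2,\ldots$ so that each set $X_i=\{v_1,\ldots,v_i\}$ is connected. For $v\in C$, let $f(v)$ be the least $i$ such that $v$ has distance at most four from $X_i$. Each set $f^{-1}(i)$ is a $(4,n)$-ball in $A$, and so by \ref{order} some $\partial_i$ is large. If $uv$ is an edge with $f(u)\le i<f(v)$, then $u,v$ have distance four and five from $X_i$. Thus every vertex of $\partial_i$ has distance between three and six from $X_i$. This proves (1).

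\bigskip
Apply (1) $4m$ times, each time within the large set just obtained, and keep $m$ steps with the same value of $r$. We obtain connected sets $X_1,\ldots,X_m$, pairwise at distance $r\ge3$, and a large set $W$ whose vertices have distance $r$ from each of them. For each $w\in W$, shortest paths to $X_1,\ldots,X_m$ provide an $r$-fan. By \ref{fan}, $W$ is the union of $O(1)$ $(5,n)$-balls in $A$, a contradiction. This proves \ref{control}.~\bbox

\section{Multicovers}

First we show that if a few vertices dominate the rays of a cover, then one of them is nearly enough.

\begin{thm}\label{gate}
Let $|Z|^m\le D$. Every sufficiently large cover whose rays are dominated by $Z$ has a large restriction with an apex in $Z$.
\end{thm}
\Proof Let the cover be $(W,\rho)$. For each stable set $\{z_1,\ldots,z_m\}\subseteq Z$, apply \ref{fan} to the set of all $4$-fans to $\{z_1\},\ldots,\{z_m\}$. This gives $O(D)$ vertices altogether. Delete their neighbours from $W$, and also $Z$ and its neighbours. The remaining set $W_1$ is large, and none of these fans has all its inner vertices in $W_1$.

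By \ref{control}, there is a large cover $(W_2,\rho')$ in $W_1$ with an apex $x\in W_1$ anticomplete to $W_2$. Choose $Z'\subseteq Z$ minimal dominating $\rho(W_2)$. If $|Z'|\ge m^\nu$, there is a stable set $\{z_1,\ldots,z_m\}\subseteq Z'$, and there are $w_1,\ldots,w_m\in W_2$ such that $z_j$ is the only neighbour of $\rho(w_j)$ in $Z'$. But then the paths with vertices $x,\rho'(w_j),w_j,\rho(w_j)$ form a $4$-fan with inner vertices in $W_1$. So $|Z'|<m^\nu$, and some member of $Z'$ is as required. This proves \ref{gate}.~\bbox

Let $1\le\xi\le\nu$. A {\em $\xi$-multicover} of $W$ is a sequence $(X_1,\rho_1),\ldots,(X_J,\rho_J)$, such that for $1\le j\le J$:
\begin{itemize}
\item $(W,\rho_j)$ is a cover, and $X_j$ is a clique of $\xi$ of its apexes;
\item $X_j$ is anticomplete to $W$, and to $X_i\cup\rho_i(W)$ for all $i>j$; and
\item for $i<j$, each vertex of $X_j$ is adjacent to all or none of $\rho_i(W)$.
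\end{itemize}
It is {\em skew} if every vertex of $X_j$ is complete to $\rho_i(W)$ for all $i<j$.

We construct multicovers as follows. Given a large set $W_{j-1}$, we choose a large $\xi$-cover in $W_{j-1}$, with map $\rho_j$ and clique $X_j$. From the covered set we delete $X_j$ and its neighbours, and then pass to one of boundedly many parts, $W_j$ say, so that the third bullet holds for $X_j$ and $W_j$. At the end we take $W=W_J$.

\begin{thm}\label{skew}
For each $\ell$ there exists $J$ such that every $\xi$-multicover of length $J$ of a sufficiently large set has a skew subsequence of length $\ell$.
\end{thm}
\Proof Number the vertices of each $X_j$. For $i<j$, give the pair $(i,j)$ colour $p$ if the $p$th vertex of $X_j$ has no neighbour in $\rho_i(W)$, choosing $p$ minimum, and colour $0$ if there is no such $p$. By Ramsey's theorem, we may assume that there are $m$ indices whose pairs all have the same colour $p>0$. Each $w\in W$, with its rays in these $m$ covers, forms a $2$-fan to the $p$th vertices of the cliques. By \ref{fan}, $W$ is dominated by $O(1)$ vertices, a contradiction.~\bbox

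Let $q=m^\nu$. For $E,Z\subseteq V(G)$, we say that a vertex $u$ is {\em attached to $Z$ over $E$} if either $u$ has a neighbour in $Z\cap E$, or no set of at most $q$ vertices of $E$ dominates $N(u)\cap Z$. This is preserved when $Z$ is enlarged. The next result will be applied twice. Roughly, it says that if the rays of each new cover are attached to a small set, then we can replace the apexes of a skew multicover by new ones and make fans.

\begin{thm}\label{engine}
Let $A_0\subseteq V(G)$, and let $\mathcal P$ be a set of covers, closed under restriction. Suppose that:
\begin{itemize}
\item[{\rm(a)}] Every sufficiently large subset of $A_0$ contains a large $1$-cover from $\mathcal P$.
\item[{\rm(b)}] For each $k$ there exists $k'$ as follows. Let $1\le\xi\le\nu$, let $A\subseteq A_0$ contain no $k$-large $(\xi+1)$-cover from $\mathcal P$, let $(W,\rho)\in\mathcal P$ be in $A$, and let $\rho(W)\subseteq E\subseteq A\setminus W$. Then there exists $P\subseteq W$ such that $W\setminus P$ is not $k'$-large, and for every clique $X\subseteq P$ of size $\xi$, there is a set $Z$ with $|Z|^m\le D$ such that every vertex of $P$ complete to $X$ is attached to $Z$ over $E$.
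\end{itemize}
Then $\mu(A_0)\le\lambda^{O(1)}$.
\end{thm}
\Proof We prove by induction on $\xi$ that every sufficiently large subset of $A_0$ contains a large $\xi$-cover from $\mathcal P$. As there are no $(\nu+1)$-covers, the result will follow. For $\xi=1$ this is (a). Assume that it holds for some $\xi\le\nu$. Fix $k$, and suppose that $A\subseteq A_0$ is sufficiently large and contains no $k$-large $(\xi+1)$-cover from $\mathcal P$.

Let $J$ satisfy \ref{skew} with $\ell=q+1$. Starting with $W_0=A$, we construct a $\xi$-multicover of length $J$ from members of $\mathcal P$, with the following additions at the $j$th step. For each nonempty $I\subseteq\{1,\ldots,j-1\}$, let
$$E_{j,I}=\bigcup_{i\in I}\rho_i(W_{j-1}),$$
and apply (b) to $(W_{j-1},\rho_{\min I})$ and $E_{j,I}$. The intersection of the resulting sets $P$ is large, and we choose the $j$th $\xi$-cover in this intersection. Thus for each $I$ there is a set $Z_{j,I}$, with $|Z_{j,I}|^m\le D$, to which all the rays of $\rho_j$ are attached over $E_{j,I}$. When forming $W_j$, we also delete the sets $Z_{j,I}$ and their neighbours.

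The set $W_J$ is large. Let $I$ index a skew subsequence of length $q+1$, and let $I'=I\setminus\{\min I\}$. For $j\in I'$, let $E_j,Z_j$ be the sets associated with $j$ and $\{i\in I:i<j\}$.

\claim{1}{There is a large set $W\subseteq W_J$ such that for all $i,j\in I$ with $i<j$, no vertex of $\rho_i(W)$ has a neighbour in $Z_j\cap E_j$.}
Fix $i,j$, and suppose that the set of $w\in W_J$ such that $\rho_i(w)$ has a neighbour in $Z_j\cap E_j$ is sufficiently large. By \ref{gate}, some $z\in Z_j\cap E_j$ is an apex of a $k$-large restriction of $(W_J,\rho_i)$. Let $h$ be the predecessor of $j$ in $I$. Since the subsequence is skew, every vertex of $X_h$ is complete to $E_j$, and $E_j$ includes $\rho_i(W_J)\cup\{z\}$. So $X_h\cup\{z\}$ is a clique of $\xi+1$ apexes of this restriction, a contradiction. Hence we may delete all such vertices $w$, for all $i,j$. This proves (1).

\bigskip
Let $w\in W$. For each $j\in I'$, we claim that some $z_j\in Z_j$ is adjacent to $\rho_j(w)$, and nonadjacent to $\rho_i(w)$ for all $i\in I$ with $i<j$. If $\rho_j(w)$ has a neighbour in $Z_j\cap E_j$, this follows from (1); and otherwise it follows from the second alternative in the definition of ``attached''. Also $z_j$ is anticomplete to $W_j$, which contains $w$ and $\rho_i(w)$ for all $i>j$.

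Thus the $q$ vertices $z_j$ are distinct, and some $m$ of them form a stable set, to which $w$ and its corresponding rays form a $2$-fan. There are only $O(D)$ possibilities for this sequence of $m$ vertices. By \ref{fan}, $W$ is dominated by $O(D)$ vertices, contradicting that $W$ is large. This proves \ref{engine}.~\bbox

\section{An outline of the rest}

Trivially $\mu_{1,n}(V(G))\le1$, and we want to bring the second subscript down. Section 6 shows that we can replace $D$ by $D^{\delta}$, for any fixed $\delta>0$, if we multiply the number of basic sets by a power of $\lambda$. We cannot afford to do this $\log\log n$ times.

Section 7 repairs the damage. Suppose that $A$ is the union of $B$ basic sets. After deleting a set whose chromatic number is small, but depends on $B$, each vertex has neighbours in only a few components of these sets. Then \ref{engine} shows that the remainder is the union of $\lambda^c$ basic sets, with $D$ replaced by $D^c$. The point is that $c$ does not depend on $B$. So we can alternate the two steps, and the costs are added rather than multiplied.

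The sets we delete are made from what we call ``thin'' sets. This bounds $\chi(G)$ in terms of the chromatic number of thin sets, and so if \ref{main} fails, thin sets of large chromatic number occur everywhere. A second application of \ref{engine} shows that this is impossible.

\section{Shrinking a dominating set}

A cover $(W,\rho)$ is {\em $a$-thin} if no $a$-spider has its body in $W$ and its feet in $\rho(W)$. In this case we also say that $W$ is $a$-thin. Thinness is preserved by restriction, and by increasing $a$.

\begin{thm}\label{inside}
If $(W,\rho)$ is a cover with at most $\Delta$ rays, there exists $Z\subseteq W$ with $|Z|=O(\Delta^\alpha)$ such that the restriction of $(W,\rho)$ to the vertices with no neighbour in $Z$ is $\alpha$-thin.
\end{thm}
\Proof Take a maximal set of $\alpha$-spiders with feet in $\rho(W)$ and with pairwise anticomplete bodies in $W$, and let $Z$ be the union of the bodies. By \ref{count}, fewer than $\alpha$ of them have any given set of feet.~\bbox

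\begin{thm}\label{apexes}
Every sufficiently large $a$-thin cover $(W,\rho)$ has a large restriction whose rays are dominated by at most $3a^\beta$ vertices of $W$. The constants here do not depend on $a$.
\end{thm}
\Proof The graph formed by the edges $w\rho(w)$ is $3$-colourable, so we may assume that $W\cap\rho(W)=\emptyset$. By \ref{control}, there is a large cover $(W',\rho')$ in $W$ with an apex $x\in W$ anticomplete to $W'$. Apply the second statement of \ref{paths} to the paths with vertices $x,\rho'(w),w$ for $w\in W'$, taking $Y=\rho(W')$.~\bbox

\begin{thm}\label{shrink}
Let $2\le\Delta\le D^\lambda$ and $\log\Delta\le\sqrt D$. If $A$ is dominated by at most $\Delta$ vertices, then $\mu(A)\le\lambda^{O(1)}$.
\end{thm}
\Proof We begin with:

\claim{1}{If $W$ is dominated by a set $Y$ with $|Y|=O(\Delta^\alpha)$, there is a cover $(W',\rho)$ with $W'\subseteq W$, $\rho(W')\subseteq Y$ and $\mu(W')=\Omega(\mu(W)/\lambda)$, such that each vertex of $W'$ is adjacent to only $O(D)$ rays.}
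Partition $W$ into $O(\lambda)$ parts, so that for each part there exists $h\ge1$ with $h\le|N(w)\cap Y|\le h\sqrt D$ for all its members $w$. Let $W'$ be the part with $\mu$ maximum. Keep each vertex of $Y$ independently with probability $\min(1,C(\log\Delta)/h)$, where $C$ is a big constant. By \ref{vc} there are only $\Delta^{O(1)}$ different sets $N(w)\cap Y$. So by Chernoff's inequality, with positive probability each $w\in W'$ has at least one and at most $O(\sqrt D\log\Delta)=O(D)$ neighbours among the vertices we keep. This proves (1).

\bigskip
For a cover as in (1), every restriction with an apex in $W'$ has $O(D)$ rays, and so has $\mu=O(1)$. Suppose that $A$ is sufficiently large, and let $(A_0,\rho)$ be the cover obtained by applying (1) to $A$.

\claim{2}{Every sufficiently large $C\subseteq A_0$ contains a large $1$-cover with $O(\Delta^\alpha)$ rays.}
Apply \ref{inside} to $(C,\rho)$, giving $Z\subseteq C$, and let $C_1$ be the set of vertices of $C$ with a neighbour in $Z$. If $C\setminus C_1$ is sufficiently large, then by \ref{apexes} with $a=\alpha$, some large restriction of $(A_0,\rho)$ has an apex in $A_0$, which is impossible. So $C_1$ is large.

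By \ref{control} there is a large cover $(W,\rho')$ in $C_1$ with an apex $x\in C_1$. For each $z\in Z$ with a neighbour in $W$, choose such a neighbour $w_z$. Then $W$ is a $(4,3|Z|)$-ball in $C$, with centre $x$ and with support consisting of the vertices $z,w_z,\rho'(w_z)$. Since this holds for all sufficiently large $C\subseteq A_0$, two applications of \ref{radius} give a large $(2,O(\Delta^\alpha))$-ball in every such set. This proves (2).

\bigskip
Let $J$ satisfy \ref{skew} with $\ell=2$. Construct a $1$-multicover of length $J$ of a large set, as follows. At each step take a cover given by (2), and apply (1) to it, with $Y$ its set of rays; the apex is still an apex. Then no apex chosen later is an apex of a large restriction of this cover. Hence no subsequence of length two is skew, contrary to \ref{skew}. This proves \ref{shrink}.~\bbox

\begin{thm}\label{few}
If $\chi(N(v))\le\lambda$ for every vertex $v$, then every set dominated by at most $2^\lambda$ vertices has chromatic number at most $\lambda^{O(1)}$.
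\end{thm}
\Proof Apply \ref{shrink} with $\sigma=1$, $D=\lambda^2$ and $\Delta=2^\lambda$. Each $(1,D)$-basic set has chromatic number at most $\lambda^3$.~\bbox

\section{Recovering the lost colours}

From now on, we assume that $n$ exceeds a suitable constant, and that $\lambda\ge(\log\log n)^2$. By \ref{polylog}, there is an integer $M=(\log n)^{O(1)}$, with $M\ge(\log n)^2$, such that every restricted graph with at most $n$ vertices is $M$-colourable. Let us say {\em thin} for $\alpha M$-thin, and let $s\ge1$ be such that every thin set in $G$ has chromatic number at most $s$.

\begin{thm}\label{tips}
Let $D\ge M$, and let $A_1,\ldots,A_r$ be nonempty and pairwise anticomplete, each dominated by at most $D$ vertices. Then there is a set $S$ with $\chi(S)=O(s\log\log n)$, such that every vertex of $G$ has neighbours in at most $D^{20\alpha^2}$ of the sets $A_i\setminus S$.
\end{thm}
\Proof Suppose that every vertex has neighbours in at most $\Delta$ of the sets $A_i$, where $\Delta\ge D^{20\alpha^2}$. A {\em pruning} is a choice of subsets $A_i'\subseteq A_i$ with $\chi(A_i\setminus A_i')\le2s$ for each $i$. We will find a pruning such that every vertex has neighbours in at most $\Delta^{1-1/(20\alpha)}$ of the sets $A_i'$. The result follows by doing this $O(\log\log n)$ times, starting with $\Delta=n$.

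Let $p=\Delta^{1/(4\alpha)}$; thus $p\ge D^{5\alpha}$. Fix an $M$-colouring of $G$. Let $X=V(G)\setminus(A_1\cup\cdots\cup A_r)$; only vertices of $X$ can have neighbours in two of the sets. For $A\subseteq V(G)$, let $\Gamma(A)$ be the set of vertices of $X$ with a neighbour in $A$.

Let $\pi$ be any probability distribution on $X$, and let $\pi_i=\pi(\Gamma(A_i))$, so $\sum\pi_i\le\Delta$. Call $i$ {\em bad} if $\pi_i>0$ and, with probability at least $p^{-2\alpha}$, $\alpha$ independent samples from $\pi$ conditioned on $\Gamma(A_i)$ all have the same colour and are the feet of an $\alpha$-spider with body in $A_i$.

\claim{1}{The sum of $\pi_i$ over all bad $i$ is $O(p^{2\alpha}\log n)$.}
We use sampling, in the manner of Clarkson and Shor~\cite{CS}. The terms with $\pi_i\le1/n$ contribute at most one. So it suffices to show that for each $N\ge1$, there are $O(Np^{2\alpha})$ bad indices $i$ with $1/(2N)<\pi_i\le1/N$.

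Take independent samples from $\pi$, their number having the Poisson distribution with mean $N$. Say $i$ is {\em realized} if exactly $\alpha$ samples lie in $\Gamma(A_i)$, and they have the same colour and are the feet of an $\alpha$-spider with body in $A_i$. Each of the indices in question is realized with probability $\Omega(p^{-2\alpha})$. But by \ref{count}, applied to the samples of each colour, the number of realized indices is at most the number of samples. Taking expectations proves (1).

\claim{2}{If $i$ is not bad, there exists $A_i'\subseteq A_i$ with $\chi(A_i\setminus A_i')\le2s$ and $\pi(\Gamma(A_i'))\le p^{-1/4}\pi_i$.}
We may assume that $\pi_i>0$. Let $A^+$ be the set of $v\in A_i$ with $\pi(\Gamma(\{v\}))\ge\pi_i/p$. Let $Y$ consist of $\lfloor p^{3/2}\rfloor$ independent samples from $\pi$ conditioned on $\Gamma(A_i)$. Since $\sqrt p\ge M$, with probability more than $1/2$ the set $Y$ dominates $A^+$. The probability that some $\alpha$ of the samples have the same colour and are the feet of an $\alpha$-spider with body in $A_i$ is at most $p^{3\alpha/2-2\alpha}<1/2$. Every $\alpha M$-spider has $\alpha$ feet of the same colour, so $A^+$ is thin.

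By \ref{inside}, there exists $Z\subseteq A_i\setminus A^+$ with $|Z|=O(D^\alpha)$, and hence $|Z|\le p^{1/4}$, such that the vertices of $A_i\setminus A^+$ with no neighbour in $Z$ form a thin set. Let $A_i'$ be the set of the other vertices of $A_i\setminus A^+$. Then $\chi(A_i\setminus A_i')\le2s$.

Suppose that $\pi(\Gamma(A_i'))>p^{-1/4}\pi_i$. Then there exist $z\in Z$ and a set $F\subseteq\Gamma(N(z)\cap A_i')$, all of one colour, with $\pi(F)\ge\pi_i/(M\sqrt p)$. Let $y_j$ $(1\le j\le\alpha^\beta)$ be independent samples from $\pi$ conditioned on $F$, and let $u_j\in N(z)\cap A_i'$ be a neighbour of $y_j$, determined by $y_j$. A given vertex of $A_i\setminus A^+$ is adjacent to a sample with probability at most $M/\sqrt p$. So with probability at least $1/2$, no $y_j$ is adjacent to $z$, or to $u_h$ for any $h\ne j$. In that case, by the first statement of \ref{paths}, some $\alpha$ of the samples are the feet of an $\alpha$-spider with body in $A_i$. By symmetry, the first $\alpha$ samples have this property with probability $\Omega(1)$. Hence the probability in the definition of ``bad'' is $\Omega((M\sqrt p)^{-\alpha})$, which exceeds $p^{-2\alpha}$, a contradiction. This proves (2).

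\bigskip
By (1) and (2), for every $\pi$ there is a pruning with
$$\sum_i\pi(\Gamma(A_i'))\le p^{-1/4}\Delta+O(\sqrt\Delta\log n)\le2p^{-1/4}\Delta.$$
By the minimax theorem, there is a random pruning such that for each $x\in X$, the expected number of $i$ with $x\in\Gamma(A_i')$ is at most $2p^{-1/4}\Delta$. Now choose the sets $A_i'$ independently, each with its distribution in this random pruning. The result is still a pruning. By Chernoff's inequality, with positive probability every $x\in X$ has neighbours in at most $4p^{-1/4}\Delta\le\Delta^{1-1/(20\alpha)}$ of these sets. This proves \ref{tips}.~\bbox

\begin{thm}\label{attach}
Let $A$ be dominated by at most $D$ vertices, and let $E\subseteq V(G)$. Then there is a set $Z$ with $|Z|=O(D^\alpha(\log n)^2)$, such that the vertices of $A$ that are not attached to $Z$ over $E$ form a thin set.
\end{thm}
\Proof Let $Y$ dominate $A$, with $|Y|\le D$. Say that $Z$ {\em catches} a spider if some vertex of its body is attached to $Z$ over $E$. We must catch all $\alpha$-spiders with body in $A$ and feet in $Y$. There are at most $D^\alpha$ choices of feet, and $n^{O(1)}$ spiders for each; so it suffices to prove the following, and apply it $O(\log n)$ times for each choice.

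\claim{1}{There is a constant $\varepsilon>0$ such that if $\mathcal S$ is a nonempty set of $\alpha$-spiders with the same feet, then some set of $O(\log n)$ vertices catches at least $\varepsilon|\mathcal S|$ of them.}
Each body has at most $b=2\alpha+1$ vertices. Let $\eta=1/(2\alpha^2)$ and $\varepsilon=\eta/(8bq)$. For a vertex $v$, let $f(v)$ be the proportion of members of $\mathcal S$ whose body contains a neighbour of $v$. If $f(e)\ge\varepsilon$ for some $e\in E$, we take $Z=\{e\}$; so we assume not.

By \ref{count}, two independent random members of $\mathcal S$ have bodies that are not anticomplete with probability at least $2\eta$; and then a vertex of the first body has a neighbour in the second. So for at least $\eta|\mathcal S|$ members of $\mathcal S$, the body contains a vertex $u$ with $f(u)\ge\eta/b$.

By Chernoff's inequality, there is a list of $N=O(\log n)$ bodies such that each such $u$ has neighbours in at least $\eta N/(2b)=4q\varepsilon N$ of them, and each $e\in E$ has neighbours in at most $2\varepsilon N$. Let $Z$ be their union. Given $u$ and at most $q$ vertices of $E$, some body in the list contains a neighbour of $u$ and no neighbour of these vertices. Thus $u$ is attached to $Z$ over $E$. This proves (1), and hence \ref{attach}.~\bbox

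We deduce the main result of this section.

\begin{thm}\label{recover}
There is a constant $c\ge1$ with the following property. Let $D\ge M$, and let $\mu_{1,D}(A)\le B$, where $1\le B\le D$. Then $\mu_{\sigma,D^c}(A)\le\lambda^c$, where $\sigma=\lambda Bs$.
\end{thm}
\Proof Partition $A$ into at most $B$ sets that are $(1,D)$-basic. Call the components of these sets with more than one vertex {\em cells}; each cell is dominated by at most $D$ vertices. Delete the other components, and for each basic set, delete the set $S$ given by \ref{tips} for its cells. Let $A_0$ be the remainder. Then $\chi(A\setminus A_0)\le\sigma$, and for every vertex $x$, the set $N(x)\cap A_0$ meets at most $BD^{20\alpha^2}$ cells.

We apply \ref{engine} to $A_0$ and $\mu_{\sigma,D^c}$, with $\mathcal P$ the set of all covers. Condition (a) holds by \ref{control}. For (b), let $W,E$ be given. Apply \ref{attach} to each cell $C$, obtaining a set $Z_C$, and let $P$ be the set of vertices $u\in W$ that are attached to $Z_C$ over $E$, where $C$ is the cell containing $u$. Then $\chi(W\setminus P)\le Bs$, and so $W\setminus P$ is $(\sigma,D^c)$-basic.

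Given a nonempty clique $X\subseteq P$, choose $x\in X$, and let $Z$ be the union of the sets $Z_C$ over the cells $C$ that meet $N(x)\cap A_0$. Every neighbour of $x$ in $P$ is attached to $Z$ over $E$. Also $|Z|\le D^{O(1)}$, so $|Z|^m\le D^c$ if $c$ is big enough. Thus (b) holds with $k'=0$.

The bound given by \ref{engine} is therefore independent of $B,D,s$ and $c$, and the result follows if $c$ is big enough. This proves \ref{recover}.~\bbox

\section{Completing the proof}

We prove \ref{main} for restricted graphs by induction on $\nu$; the case $\nu=1$ is trivial. We may assume that $n$ exceeds any given constant, since $\log\log n\ge2$. By the inductive hypothesis we can choose $\lambda$ with
$$(\log\log n)^2\le\lambda\le(\log\log n)^{O(1)},$$
such that $\chi(N(v))\le\lambda$ for every vertex $v$ of every restricted graph with at most $n$ vertices. We must show that $\chi(G)\le\lambda^{O(1)}$. First we show that only thin sets matter.

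\begin{thm}\label{tothin}
If $s\ge1$ and every thin set in $G$ has chromatic number at most $s$, then $\chi(G)\le\lambda^{O(1)}s$.
\end{thm}
\Proof Let $c$ be as in \ref{recover}.

\claim{1}{If $M^{2c}\le\Delta\le n$ and $\mu_{1,\Delta}(A)\le\lambda^c$, there exists $A'\subseteq A$ such that $\chi(A\setminus A')\le\lambda^{O(1)}s$ and $\mu_{1,\sqrt\Delta}(A')\le\lambda^c$.}
Let $D=\Delta^{1/(2c)}\ge M$. Then $\Delta\le D^\lambda$ and $\log\Delta\le\sqrt D$. Applying \ref{shrink} to the components of the basic sets, we deduce that $\mu_{1,D}(A)\le B$, where $B=\lambda^{O(1)}\le D$. By \ref{recover}, $A$ is the union of at most $\lambda^c$ sets that are $(\lambda Bs,\sqrt\Delta)$-basic. Delete from each of them its components of chromatic number at most $\lambda Bs$, and let $A'$ be the union of the remainders. This proves (1).

\bigskip
Start with $A=V(G)$ and $\Delta=n$, and apply (1) until $\Delta<M^{2c}$. This takes at most $\log\log n$ steps, so the deleted vertices induce a graph of chromatic number at most $\lambda^{O(1)}s$. Since $M^{2c}\le2^\lambda$, the remainder has chromatic number at most $\lambda^{O(1)}$ by \ref{few}. This proves \ref{tothin}.~\bbox

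\noindent{\bf Proof of \ref{main}.}\ \ Let $D=(3\nu(\alpha M)^\beta)^m$ and $\mu=\mu_{1,D}$. Since $D\le2^\lambda$, \ref{few} implies that
$$\mu(A)\le\chi(A)\le\lambda^{O(1)}\mu(A)$$
for every $A\subseteq V(G)$. So it suffices to verify the hypotheses of \ref{engine}, with $A_0=V(G)$ and $\mathcal P$ the set of thin covers. By \ref{apexes} and \ref{gate} we have:

\claim{1}{Every sufficiently large thin cover $(W,\rho)$ has a large restriction with an apex in $W$.}
If $A$ is sufficiently large, then \ref{tothin}, applied to $G[A]$, gives a large thin cover in $A$. With (1), this proves (a).

Now let $k,\xi,A,(W,\rho),E$ be as in (b). Let $P$ be the set of vertices of $W$ that are apexes of $k$-large restrictions of $(W,\rho)$. By (1), applied to $(W\setminus P,\rho)$, the set $W\setminus P$ is not $k'$-large, for suitable $k'$.

Let $X\subseteq P$ be a clique of size $\xi$. For $x\in X$, let $Y_x$ be the set of rays of $(W,\rho)$ nonadjacent to $x$. Apply the third statement of \ref{paths} to $Y_x$ and the edges of $G[W]$ incident with $x$. Since the cover is thin, there exists $Z_x\subseteq Y_x$ with $|Z_x|\le(\alpha M)^\beta$, such that every vertex of $N(x)\cap W$ with a neighbour in $Y_x$ has a neighbour in $Z_x$. Let $Z$ be the union of the sets $Z_x$. Then $Z\subseteq E$ and $|Z|^m\le D$.

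Let $u\in P$ be complete to $X$. Then $u$ is an apex of a $k$-large restriction of $(W,\rho)$. This restriction is not a $(\xi+1)$-cover in $A$, so one of its rays is nonadjacent to some $x\in X$. Thus $u$ has a neighbour in $Y_x$, and hence in $Z\cap E$. This proves (b).

By \ref{engine}, $\mu(V(G))\le\lambda^{O(1)}$, and so $\chi(G)\le(\log\log n)^{O(1)}$. This proves \ref{main}.~\bbox

Our exponent depends on $H$ as well as on $\nu$, and we do not know whether it must. Is \ref{lower} the truth? In particular, does every triangle-free $H$-subdivision-free graph with $n$ vertices have chromatic number $O(\log\log n)$?

\end{document}
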